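# Validity and Metastability of the Cauchy–Born Rule for Crystals of Identical Atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the range of validity of the Cauchy–Born rule when atoms are free to change their neighbours. A crystal under a small shear stress $\tau$ is separated from all states of lower energy by a barrier of order $\log(1/\tau)$ in two dimensions and $\tau^{-1}\log^2(1/\tau)$ in three, however many atoms are allowed to move. In a clamped sample of radius $N$ it is the global minimiser up to, and only up to, shear strains of order $N^{-1}\log N$.

The results hold for finite range many-body potentials whose stress-free ground state is a non-degenerate Bravais lattice. Competing configurations may contain arbitrary defects. The proofs rest on (i) a distortion field that linearises any atomistic configuration up to controlled errors; and (ii) a logarithmically improved isoperimetric inequality for plastic slip, which needs no separation between dislocations.

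## 1. Introduction

The Cauchy–Born rule states that a crystal responds to an affine boundary displacement by deforming homogeneously. It supplies the continuum model in atomistic-to-continuum coupling methods. The error analysis of such methods by Li, Ortner, Shapeev and Van Koten [23] shows that they approximate a given stable *local* minimiser of the atomistic energy. It leaves aside a prior question: why should the material outside the atomistic region stay in the Cauchy–Born state, when rearranging its atoms could lower the energy?

Two kinds of rigorous results are available. Friesecke and Theil [16] and Conti, Dolzmann, Kirchheim and Müller [9] prove the rule for global minimisers at small strain, but for lattices in which every atom keeps its neighbours. For identical atoms this must fail in large samples, because slip by a lattice vector relieves shear at no bulk cost [7, 15]. The results of E and Ming [13], Ortner and Theil [28] and Braun and Schmidt [4] admit realistic potentials, but compare only with small perturbations. A single displaced atom leaves the neighbourhood they control, so the energy barrier they certify stays bounded as the stress tends to zero.

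Dislocation theory predicts much more. Growing one glide loop under a shear stress $\tau$ costs $\log(1/\tau)$ in two dimensions [6] and $\tau^{-1}\log^2(1/\tau)$ in three [20]. The same balance gives the critical size for strained layers [26]. These calculations follow one mechanism and hence give only upper bounds. Sausset, Biroli and Kurchan [30], who derive bounds of this kind, state as an open question whether more complicated and faster processes exist. We prove that at the level of energy barriers, and up to constant factors, none does.

There are two main difficulties.

1. *No reference configuration.* A competitor may contain voids, rotated grains, disclinations and amorphous regions, so it has no displacement field. We fit lattices locally, following Luckhaus, Mugnai and Wohlgemuth [24, 25]. We then use the Christoffel identity, in place of a rigidity estimate such as [27], to show that large rotations occupy a negligible volume; see §4.2.

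2. *The logarithm.* We must show that every dislocation network pays a logarithmic factor for the slip it produces. For planar continuum models, lower bounds without separation assumptions are proved in [12, 19, 22]. The three-dimensional results known to us [10, 11, 18] assume dilute dislocations, and a dense wall does not in fact pay the logarithm. We introduce a concave functional of the coarse-grained Burgers vectors. At every scale, either it decreases or elastic energy is spent; see §4.4.

In §2 we introduce the model, and in §3 we state the main results and our conclusions. In §4 we formulate the intermediate results and deduce the theorems from them. Their proofs occupy §5–§7.

## 2. Prerequisites

### 2.1. Notation

Let $d\in\{2,3\}$ and $\Lambda=\mathsf A\mathbb Z^d$ with $|\det\mathsf A|=1$. We write $\Lambda_*=\Lambda\setminus\{0\}$ and $\mathcal C=\mathsf A[0,1)^d$, and set $a=\operatorname{diam}\mathcal C$ and $\ell=\min_{\lambda\in\Lambda_*}|\lambda|$. Every point lies within $a/2$ of $\Lambda$.

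Matrices carry the Frobenius norm, and $\operatorname{dev}$ is the trace-free part. $B_r(x)$ is the closed ball, $B_r=B_r(0)$, and $Z_r$ is the closed $r$-neighbourhood of a set $Z$.

Constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $\mathsf A$ and on the data $V,r_0,\gamma$ below.

### 2.2. The atomistic model

A *site potential* $V$ assigns a real number to every finite set $S\subset\mathbb R^d\setminus\{0\}$. We assume:

- **(V1)** for each $k$, the map $(z_1,\dots,z_k)\mapsto V(\{z_1,\dots,z_k\})$ is $C^3$ on tuples of distinct non-zero points;
- **(V2)** $V(S)=V(S\cap B_{r_{\rm cut}})$, which also defines $V$ on locally finite sets;
- **(V3)** $V(\mathsf QS)=V(S)$ for all $\mathsf Q\in O(d)$.

The Cauchy–Born energy density is $W(\mathsf F)=V(\mathsf F\Lambda_*)$.

A *configuration with far field $\mathsf F$* is a set $X=y(\Lambda)$, where $y$ is injective and $y(\lambda)=\mathsf F\lambda$ for all but finitely many $\lambda$. Its energy is the finite sum
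$$\mathscr E_{\mathsf F}(X)=\sum_{x\in X}\big(V(X_x)-W(\mathsf F)\big),\qquad X_x=(X-x)\setminus\{0\}.$$
The energy does not depend on the labelling $y$.

We fix a hard-core radius $0<r_0\le 1/(4|\mathsf A^{-1}|)$, which may be arbitrarily small. Let $\mathscr X(\mathsf F)$ be the set of configurations with far field $\mathsf F$ whose atoms are at least $r_0$ apart. Let $\mathscr X_N(\mathsf F)$ consist of those that coincide with $\mathsf F\Lambda$ outside $\mathsf FB_N$.

Finally, $\mathscr Y$ denotes the configurations with far field $\mathsf I$ whose atoms are at least $r_0/2$ apart. We always take $|\mathsf F-\mathsf I|\le 1/10$, so that $\mathsf F^{-1}X\in\mathscr Y$ for $X\in\mathscr X(\mathsf F)$.

### 2.3. The crystallisation hypothesis

For $Y\in\mathscr Y$ and $x\in Y$, we measure the local deviation from a rotated lattice by
$$\delta(x)=\min_{\mathsf Q\in O(d)}\ \max_{|z|\le4a}\big|\operatorname{dist}(x+z,Y)-\operatorname{dist}(z,\mathsf Q\Lambda)\big|,\qquad \mathscr D(Y)=\sum_{x\in Y}\delta(x)^2. \tag{2.1}$$
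Since $\delta\le4a$, the quantity $\mathscr D$ is comparable to the number of defective atoms plus the squared elastic strain. Our standing assumptions concern only the unloaded crystal:

- **(A1)** $\partial W(\mathsf I)=0$;
- **(A2)** there is $\gamma>0$ such that $\mathscr E_{\mathsf I}(Y)\ge\gamma\,\mathscr D(Y)$ for all $Y\in\mathscr Y$.

Assumption (A2) is a quantitative form of the crystallisation property studied in [14, 31].

**Remark 2.1 (Examples).** 1. Every Bravais lattice admits such a potential. In the spirit of [2], put $m_S=\sum_{z\in S}\eta(z)\phi(\cdot-z)\in L^2$. Here $\eta,\phi\in C_c^\infty$ are radial bump functions, $\eta=1$ on $B_{9a}$, and $\operatorname{supp}\phi=B_{r_0/8}$.

The orbit $\mathscr O=\{m_{\mathsf Q\Lambda_*}:\mathsf Q\in O(d)\}$ is a compact smooth submanifold of $L^2$. Hence $V(S)=\psi(\operatorname{dist}^2(m_S,\mathscr O))$ satisfies (V1)–(V3) if $\psi$ is smooth, non-decreasing, equal to the identity near $0$ and constant beyond a small threshold. The bumps in $m_{Y_x}$ have disjoint supports, so $V(Y_x)\gtrsim\delta(x)^2$. Since $W(\mathsf I)=0$, this gives (A1) and (A2).

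2. For the planar triangular lattice one may take a pair potential $V(S)=\frac12\sum_{z\in S}\phi(|z|/\ell)$. Let $\phi\in C^3(0,\infty)$ have the unique minimum $\phi(1)=-1$, with $\phi''(1)>0$. Let $\phi=0$ on $[1+\alpha,\infty)$ and $\phi\ge K$ on $(0,1-\alpha]$, with $\alpha$ small and $K=K(r_0)$ large.

We count neighbours as in [31]. Call a pair *close* if its length is at most $(1-\alpha)\ell$, and a *bond* if it is not close and is shorter than $(1+\alpha)\ell$. If seven atoms lie within $(1+\sqrt\alpha)\ell$ of an eighth, two of the eight form a close pair. For large $K$, the close pairs therefore pay for all atoms with more than six bonds. Thus $\mathscr E_{\mathsf I}$ controls the number of close pairs, the number of atoms without exactly six bonds, and the sum of squared bond strains.

Away from these defects, the neighbours of an atom form a hexagon with sides $\ell+O(\alpha)$. The sides are bonds, since otherwise an endpoint would have seven atoms nearby. The bonds thus triangulate the region, with six triangles at each atom, and $\delta(x)$ is bounded by a multiple of the largest nearby bond strain. This gives (A2), and (A1) follows from $\phi'(1)=0$.

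### 2.4. Strain and shear stress

With the Cauchy–Born state $\mathsf F\Lambda$ we associate
$$\varepsilon=|\mathsf F-\mathsf I|,\qquad \mathsf S=\mathsf F^{\mathsf T}\partial W(\mathsf F),\qquad \tau=|\operatorname{dev}\mathsf S|.$$
By (A1), $\tau\le|\mathsf S|\lesssim\varepsilon$. If $\mathsf F=\mathsf I+t\mathsf G$ and $\partial^2W(\mathsf I):\mathsf G$ is not a multiple of $\mathsf I$, then $\tau$ and $\varepsilon$ are both of order $t$ as $t\downarrow0$. We call such a load *non-hydrostatic*.

## 3. Main Results

### 3.1. The energy barrier

An *escape path* is a family $X_t=y_t(\Lambda)\in\mathscr X(\mathsf F)$, $t\in[0,1]$, in which finitely many atoms move continuously, with $X_0=\mathsf F\Lambda$ and $\mathscr E_{\mathsf F}(X_1)<0$. There is no bound on the number of moving atoms or on the distance they travel. We define
$$\mathscr B(\mathsf F)=\inf_{\text{escape paths}}\ \max_t\ \mathscr E_{\mathsf F}(X_t),\qquad 
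\Theta(\tau)=\begin{cases}\log(1/\tau),&d=2,\\ \tau^{-1}\log^2(1/\tau),&d=3,\end{cases}$$
with $\Theta(0)=\infty$ and $\inf\emptyset=\infty$.

**Theorem 3.1.** *There exist $c,C,\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$. Every $X\in\mathscr X(\mathsf F)$ with $\mathscr D(\mathsf F^{-1}X)\le c\min\{\Theta(\tau),\varepsilon^{1-d}\}$ satisfies*
$$\mathscr E_{\mathsf F}(X)\ge\tfrac\gamma2\,\mathscr D(\mathsf F^{-1}X). \tag{3.1}$$
*Moreover,*
$$c\min\{\Theta(\tau),\varepsilon^{1-d}\}\le\mathscr B(\mathsf F)\le C\,\Theta(\tau). \tag{3.2}$$
*In particular, for every non-hydrostatic load the barrier is of exact order $\Theta(\tau)$ as the load tends to zero.*

### 3.2. Global minimisers

**Theorem 3.2.** *There exist $c,C,N_0>0$ such that the following holds for $N\ge N_0$.*

*(a) If $\varepsilon\le cN^{-1}\log N$, then (3.1) holds for all $X\in\mathscr X_N(\mathsf F)$. Hence $\mathsf F\Lambda$ is the unique global minimiser of $\mathscr E_{\mathsf F}$ in $\mathscr X_N(\mathsf F)$.*

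*(b) If $\tau\ge CN^{-1}\log N$, then $\mathsf F\Lambda$ is not a global minimiser in $\mathscr X_N(\mathsf F)$.*

### 3.3. Conclusion

A sheared Cauchy–Born state is the true ground state in samples of radius up to order $\tau^{-1}\log(1/\tau)$. In larger samples it is only metastable, so the restriction to local minimisers in [23] cannot be removed under an applied shear. The local minimum is, however, a deep one. Its basin contains all configurations with $\mathscr D$ up to order $\Theta(\tau)$, whatever their defect content, and no way out is cheaper in order of magnitude than a single glide loop.

The results are conditional on crystallisation at zero stress, and we do not identify the optimal constants. For almost hydrostatic loads the two bounds in (3.2) need not match; $\varepsilon^{1-d}$ is the scaling one expects from cavitation. We also do not treat inhomogeneous base states, such as the elastic fields of pre-existing dislocations.

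## 4. Key Intermediate Results

### 4.1. Framework

We write $X=\mathsf FY$ with $Y\in\mathscr Y$, and set
$$M=\mathscr D(Y),\qquad H=M+M^{d/(d-1)}.$$
The energy of $X$ is that of $Y$, which is at least $\gamma M$, minus the work of the applied stress. We express this work through the integral of a distortion field $\beta$, which represents the total plastic slip. We then bound that integral in terms of $M$. Errors of size $H$ in the slip will be negligible.

### 4.2. The distortion field

For an oriented closed polygon $\Gamma$ and a matrix field $\beta$, let $b(\Gamma)=\oint_\Gamma\beta\,dz\in\mathbb R^d$. Scalar functions are integrated along $\Gamma$ with respect to arc length.

**Lemma 4.1.** *For every $Y\in\mathscr Y$ there are $\beta\in C_c^\infty(\mathbb R^d;\mathbb R^{d\times d})$ and bounded, compactly supported Borel functions $\mu,h\ge0$, with $\|\mu\|_{L^2}^2\lesssim M$ and $\|h\|_{L^1}\lesssim H$, such that*

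- **(B1)** $|\beta+\beta^{\mathsf T}|\le\mu+h$;
- **(B2)** $\operatorname{dist}(b(\Gamma),\Lambda)\le\int_\Gamma h$ *for every closed polygon $\Gamma$;*
- **(B3)** $\nabla\beta=f+\operatorname{div}g$, *where* $\|f\|_{L^1}+\|g\|_{L^2}^2\lesssim M$.

*If $Y=\Lambda$ outside $B_N$, then $\operatorname{supp}\beta\subset B_{N+C}$. If $M=0$, then $Y=\Lambda$.*

The proof is given in §5.

### 4.3. The work of the applied stress

**Lemma 4.2.** *The field $\beta$ constructed for Lemma 4.1 satisfies*
$$\mathscr E_{\mathsf F}(\mathsf FY)=\mathscr E_{\mathsf I}(Y)-\operatorname{dev}\mathsf S:\int\beta+O(\varepsilon H). \tag{4.1}$$

For heavily damaged samples a cruder estimate is more useful.

**Lemma 4.3.** *If $Y=\Lambda$ outside $B_N$, with $N\ge1$, then*
$$|\mathscr E_{\mathsf F}(\mathsf FY)-\mathscr E_{\mathsf I}(Y)|\lesssim\varepsilon^2N^d+\varepsilon N^{d/2}M^{1/2}.$$

These lemmas are proved in §6.1 and §6.2.

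### 4.4. The slip inequality

**Proposition 4.4.** *There is $c_0>0$ with the following property. Let $\beta$ be as in Lemma 4.1, with $M>0$ and $\operatorname{supp}\beta\subset B_N$. Then, for every integer $J\ge8$,*
$$\Big|\int\beta\,\Big|\lesssim200^JH+\begin{cases}\dfrac MJ\min\Big\{\dfrac MJ,N\Big\}+\dfrac{M^2}{J^4},&d=3,\\[2mm] NM/J,&d=2,\ M\le c_0J^5,\\ 0,&d=2,\ M\le c_0J.\end{cases}$$

For large $M$, a suitable choice of $J$ gives $|\int\beta|\lesssim M^2/\log^2M$ if $d=3$, and $|\int\beta|\lesssim e^{CM}$ if $d=2$. These are the orders attained by a single loop or dipole.

The proof is given in §7. Summation over scales goes back to the vortex ball construction [21, 29], and the selection of a good grid is familiar from [1]. Our functional was suggested by the weak-type estimates for $BV$ functions in [5, 8].

### 4.5. Glide loops

The next lemma is the classical loop calculation [20], adapted to our model. It is proved in §6.3.

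**Lemma 4.5.** *There is a continuous family $X_R\in\mathscr X_{C_1(1+R)}(\mathsf F)$, $R\ge0$, with $X_0=\mathsf F\Lambda$ and*
$$\mathscr E_{\mathsf F}(X_R)\le-c\,\tau R^{d-1}+C(2+R)^{d-2}\log(2+R).$$

### 4.6. Proofs of the main results

By (A2) and (4.1), inequality (3.1) follows once
$$\Big(\varepsilon H+\tau\Big|\int\beta\,\Big|\Big)\Big/M \tag{4.2}$$
is smaller than a fixed constant. We may assume $M>0$.

*Proof of Theorem 3.1.* Let $M\le M_*:=c_*\min\{\Theta(\tau),\varepsilon^{1-d}\}$, with $c_*\le1$ to be chosen. Then
$$\varepsilon H/M\le\varepsilon_0+c_*^{1/(d-1)}.$$
If $\tau>0$, take $J=\lfloor\log(1/\tau)/(4\log200)\rfloor$. Then $200^J\le\tau^{-1/4}$, and $J\ge8$ for small $\varepsilon_0$. For $d=3$, Proposition 4.4 gives
$$\frac\tau M\Big|\int\beta\,\Big|\lesssim\tau^{3/4}(1+M^{1/2})+\frac{\tau M}{J^2}\lesssim\tau^{1/4}\log(1/\tau)+c_*.$$
For $d=2$ and small $c_*$ we have $M\le c_0J$, so the same quantity is $O(\tau^{3/4}\log(1/\tau))$. Thus (4.2) is small when $c_*$ and $\varepsilon_0$ are small. This proves (3.1).

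Along an escape path, $t\mapsto\mathscr D(\mathsf F^{-1}X_t)$ is continuous by (2.1). It starts at $0$, and by (3.1) it ends above $M_*$. It therefore takes the value $M_*$, at which point the energy is at least $\gamma M_*/2$. This is the lower bound in (3.2).

For the upper bound, follow $X_R$ from $R=0$ to $R=C'\tau^{-1}\log(1/\tau)$. For large $C'$ the final energy is negative. The energy along the path is at most $C\Theta(\tau)$. ∎

*Proof of Theorem 3.2.* Let $\varepsilon\le c_*N^{-1}\log N$. By Lemma 4.3 and Young's inequality,
$$\mathscr E_{\mathsf F}(\mathsf FY)\ge\tfrac34\gamma M-C\varepsilon^2N^d.$$
For small $c_*$, this proves (3.1) when $M\ge N^{d-2}\log^2N$.

Otherwise $H/M\lesssim N^{1/2}\log^2N$. Take $J=\lfloor\log N/(4\log200)\rfloor$. For large $N$ we have $J\ge8$ and $\operatorname{supp}\beta\subset B_{2N}$, and also $M\le c_0J^5$ if $d=2$. By Proposition 4.4, the quantity (4.2) is at most a constant times
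$$\varepsilon\Big(N^{3/4}\log^2N+\frac N{\log N}+\frac{N\log^2N}{\log^4N}\Big)\lesssim c_*.$$
This proves (3.1). Uniqueness follows from the last statement of Lemma 4.1.

Part (b) is Lemma 4.5 with $R=N/C_1-1$. ∎

## 5. Construction of the Distortion Field

### 5.1. Lattice charts

Let $\mathcal G$ be the group of isometries that preserve $\Lambda$, and let $\mathcal P=\mathcal G\cap O(d)$. Fix a small constant $\delta_0>0$. Call $x\in Y$ *good* if $\delta(x)\le\delta_0$, and *bad* otherwise. There are at most $M/\delta_0^2$ bad atoms. Set
$$U=\{z:\operatorname{dist}(z,Y)<a,\ B_{2a}(z)\text{ contains no bad atom}\},\qquad \mu_0(z)=\max_{x\in Y\cap B_{2a}(z)}\delta(x),$$
where the empty maximum is $0$. Then $U$ is open and $\|\mu_0\|_{L^2}^2\lesssim M$.

For a good atom $x$, choose a minimiser $\mathsf Q_x$ in (2.1) and put $\xi_x(z)=\mathsf Q_x^{\mathsf T}(z-x)$. Thus
$$|\operatorname{dist}(z,Y)-\operatorname{dist}(\xi_x(z),\Lambda)|\le\delta(x)\qquad\text{for }z\in B_{4a}(x). \tag{5.1}$$
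In particular, $\operatorname{dist}(z,Y)\le a/2+\delta_0<a$ on this ball. It follows that every point of $\partial U$ lies within $2a$ of a bad atom.

**Lemma 5.1.** *There is a family of smooth maps $\xi$ from open subsets of $U$ to $\mathbb R^d$, called charts, with the following properties.*

1. *Every ball in $U$ carries a chart. The charts on a connected set are obtained from any one of them by composition with the elements of $\mathcal G$.*
2. $|\nabla\xi^{\mathsf T}\nabla\xi-\mathsf I|+|\nabla^2\xi|\lesssim\mu_0$.
3. *$\xi(z)\in\Lambda$ if and only if $z\in Y$.*
4. *If $Y=\Lambda$ in $B_{10a}(z)$, then the identity is a chart near $z$.*

*Proof.* *Step 1: transition maps.* Let $x,x'$ be good atoms with $|x-x'|\le3a$. By (5.1), the isometry $\xi_x\circ\xi_{x'}^{-1}$ sends each of $0,\mathsf Ae_1,\dots,\mathsf Ae_d$ to within $\delta(x)+\delta(x')$ of a lattice point. Let $\iota_{xx'}$ be the affine map that sends them exactly to those lattice points.

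Its linear part maps $\Lambda$ into $\Lambda$ and lies within $C\delta_0$ of $O(d)$. Matrices that map $\Lambda$ into itself form a closed discrete set. For small $\delta_0$ the linear part is therefore orthogonal, and so $\iota_{xx'}\in\mathcal G$. Moreover,
$$|\xi_x-\iota_{xx'}\circ\xi_{x'}|\lesssim\delta(x)+\delta(x')\quad\text{on }B_{4a}(x). \tag{5.2}$$
Since $\mathcal G$ is discrete, (5.2) implies $\iota_{xx'}\iota_{x'x''}=\iota_{xx''}$ whenever all three maps are defined.

*Step 2: gluing.* Take smooth cut-offs $0\le\eta,\eta_0\le1$. Let $\eta=1$ on $B_a$ with support in $B_{2a}$, and let $\eta_0=1$ on $B_{r_0/8}$ with support in $B_{r_0/4}$. Put
$$\tilde\varphi_x(z)=\eta(z-x)\prod_{x'\in Y\setminus\{x\}}\big(1-\eta_0(z-x')\big).$$
For $z\in U$, a nearest atom $x$ has $\tilde\varphi_x(z)=1$. Hence $\varphi_x=\tilde\varphi_x/\sum_{x'}\tilde\varphi_{x'}$ is a partition of unity on $U$ with uniformly bounded derivatives. It satisfies $\varphi_x=1$ on $U\cap B_{r_0/8}(x)$.

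For $x_0\in Y$ define, on $\{z\in U:|z-x_0|<a\}$,
$$\xi^{x_0}=\sum_x\varphi_x\;\iota_{x_0x}\circ\xi_x.$$
By (5.2), the difference $\xi^{x_0}-\xi_{x_0}$ and its first two derivatives are $O(\mu_0)$. By Step 1, $\xi^{x_0}=\iota_{x_0x_1}\circ\xi^{x_1}$ on overlaps. A chart is a map that is locally of the form $\iota\circ\xi^{x_0}$ with $\iota\in\mathcal G$.

*Step 3: properties.* Property 2 is now clear. In particular, charts are local diffeomorphisms, and property 1 follows by continuation along paths.

If $z\in Y$, then $\xi^{x_0}(z)=\iota_{x_0z}(0)\in\Lambda$. Conversely, suppose $\xi^{x_0}(z)\in\Lambda$. By (5.1) there is an atom $x$ with $|z-x|\le C\delta_0\le r_0/8$. Then $\varphi_x(z)=1$, so $\xi^{x_0}(z)$ has distance $|z-x|<\ell$ from the lattice point $\iota_{x_0x}(0)$. Hence $z=x$, which proves property 3.

In the situation of property 4, all the relevant $\delta(x)$ vanish and $\xi^{x_0}=\xi_{x_0}\in\mathcal G$. ∎

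### 5.2. Proof of Lemma 4.1

*Step 1: definition.* Let $\kappa$ be the indicator of $\{\operatorname{dist}(\cdot,U^c)>2\}$, mollified at radius $1$. It is supported in $U$, and it is locally equal to $0$ or $1$ except within $2a+3$ of a bad atom. Thus
$$\|\nabla\kappa\|_{L^1}+|\{0<\kappa<1\}_r|\le C_rM\qquad\text{for each fixed }r.$$

Choose $\theta_0\le1/10$ so small that the images of $\{|\mathsf B-\mathsf I|<\theta_0\}$ under left multiplication by the elements of $\mathcal P$ are disjoint. Let $0\le\theta\le1$ be smooth, supported in this set, and equal to $1$ for $|\mathsf B-\mathsf I|\le\theta_0/2$. Define
$$\chi=\kappa\sum_{\mathsf P\in\mathcal P}\theta(\mathsf P\nabla\xi),\qquad\beta=\kappa\sum_{\mathsf P\in\mathcal P}\theta(\mathsf P\nabla\xi)(\mathsf P\nabla\xi-\mathsf I).$$
These functions do not depend on the chart, and we extend them by zero outside $U$. They are smooth, uniformly bounded and uniformly Lipschitz.

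Where $\chi>0$ there is a chart with $|\nabla\xi-\mathsf I|<\theta_0$, unique up to translation by $\Lambda$. We call it *aligned*. For this chart, $\beta=\chi(\nabla\xi-\mathsf I)$. If $Y=\Lambda$ outside $B_N$, then $\chi=1$ and $\beta=0$ outside $B_{N+C}$.

*Step 2: the gradient.* Write $\mathsf B=\nabla\xi$ and $\mathsf E=\mathsf B^{\mathsf T}\mathsf B-\mathsf I$. The Christoffel identity reads
$$\partial_j\partial_k\xi=\tfrac12\sum_m\big(\partial_j\mathsf E_{km}+\partial_k\mathsf E_{jm}-\partial_m\mathsf E_{jk}\big)\,\mathsf B^{-\mathsf T}e_m.$$
Let $\Phi$ be smooth, with $\Phi(\mathsf P\mathsf B)=\Phi(\mathsf B)$ for all $\mathsf P\in\mathcal P$. The chain rule gives
$$\partial_j[\Phi(\mathsf B)]=\sum_l\mathbb A_{jl}(\mathsf B):\partial_l\mathsf E,$$
where the $\mathbb A_{jl}$ are smooth near $O(d)$ and have the same invariance. Since $|\mathsf E|+|\nabla\mathsf B|\lesssim\mu_0$, we obtain
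$$\partial_j[\kappa\Phi(\mathsf B)]=\sum_l\partial_l\big[\kappa\,\mathbb A_{jl}(\mathsf B):\mathsf E\big]+O(\mu_0^2+|\nabla\kappa|).$$
All terms are globally defined. Hence, if $u$ is $1-\chi$ or an entry of $\beta$, there are compactly supported $f,g$ with
$$\nabla u=f+\operatorname{div}g,\qquad\|f\|_{L^1}+\|g\|_{L^2}^2\lesssim M. \tag{5.3}$$
This proves (B3).

*Step 3: the $L^2$ norm.* We claim that
$$\|1-\chi\|_{L^2}^2+\|\beta\|_{L^2}^2\lesssim H. \tag{5.4}$$

For $d=3$, write $u=u_1+u_2$ with $u_1=\Delta^{-1}\operatorname{div}f$ and $u_2=\Delta^{-1}\operatorname{div}\operatorname{div}g$. Then $\|u_2\|_{L^2}^2\lesssim M$. The weak-type estimate for the Riesz potential gives $|\{|u_1|>t\}|\lesssim(M/t)^{3/2}$. Since $|u|\le\min\{|u_1|,C\}+|u_2|$, integration in $t$ gives (5.4).

For $d=2$ we use, as in [17], the Bourgain–Brezis theorem [3, Theorem 1]. It states that every $v\in L^2$ with mean zero on the square two-dimensional torus can be written as $v=\operatorname{div}w$, with
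$$\|w\|_{L^\infty}+\|\nabla w\|_{L^2}\le C\|v\|_{L^2}.$$
By scaling, $C$ does not depend on the side length. Apply this to $v=u-\bar u$ on a large torus, where $\bar u$ is the mean, and test (5.3) with $w$. This gives $\|u-\bar u\|_{L^2}\lesssim M+M^{1/2}$. Letting the side length tend to infinity yields (5.4).

*Step 4: the exceptional set.* Let $Z=\{\chi\ne1\}$. At a point of $Z$, either $0<\kappa<1$, or $\chi\le1/2$, or $|\beta|\ge\theta_0/4$. In the last two cases, $|1-\chi|+|\beta|\ge c$ on a ball of fixed radius around the point. A covering argument and (5.4) give
$$|Z_r|+\#(Y\cap Z_r)\le C_rH\qquad\text{for each fixed }r. \tag{5.5}$$

Put $\mu=C\mu_0$ and $h=C(|\beta|^2+\mathbb 1_{Z_1})$, with $C$ large. Outside $Z$ we have $\beta+\beta^{\mathsf T}=\mathsf E-\beta^{\mathsf T}\beta$. On $Z$, the field $\beta$ is bounded. This gives (B1).

If $\Gamma$ avoids $Z$, an aligned chart continued along $\Gamma$ returns to a lattice translate of itself. Hence $b(\Gamma)\in\Lambda$. If $\Gamma$ meets $Z$, then either $\Gamma\subset Z_1$ and $|b(\Gamma)|\le\int_\Gamma h$, or $\Gamma$ has length at least $1$ in $Z_1$ and $\int_\Gamma h\ge a$. This proves (B2).

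Finally, if $M=0$, then $Z=\emptyset$ and $\beta=0$. The identity is then a global chart, so $Y=\Lambda$. ∎

## 6. Proofs of the Energy Expansions

Let $\mathcal R=\Lambda_*\cap B_{2r_{\rm cut}}$, $r_1=10(r_{\rm cut}+a)$ and $\mathcal V(S)=V(\mathsf FS)-V(S)$. Then
$$\mathscr E_{\mathsf F}(\mathsf FY)-\mathscr E_{\mathsf I}(Y)=\sum_{x\in Y}\big(\mathcal V(Y_x)-\mathcal V(\mathcal R)\big). \tag{6.1}$$
By (V1) and (V2), $\mathcal V$ and its first two derivatives are $O(\varepsilon)$ on uniformly separated configurations.

### 6.1. Proof of Lemma 4.2

*Step 1: local displacements.* Let $x\in Y\setminus Z_{r_1}$, and take the aligned chart on $B_{r_1}(x)$ with $\xi(x)=0$. Since $|\nabla\xi-\mathsf I|\le1/10$, this chart is injective and its inverse $y_x$ is defined on $B_{r_1/2}$. Put
$$v_x(\zeta)=y_x(\zeta)-x-\zeta,\qquad x_\lambda=y_x(\lambda)\quad(\lambda\in\Lambda\cap B_{r_1/2}).$$
By Lemma 5.1, the $x_\lambda$ are atoms. Those with $\lambda\in\mathcal R$ include all atoms that contribute to $\mathcal V(Y_x)$.

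Let $Y^\circ=Y\setminus Z_{2r_1}$. For $x\in Y^\circ$ and $|\lambda|,|\zeta|\le r_1/5$, we have $y_{x_\lambda}(\zeta)=y_x(\lambda+\zeta)$, that is,
$$v_x(\lambda+\zeta)=v_x(\lambda)+v_{x_\lambda}(\zeta). \tag{6.2}$$
In particular $(x_\lambda)_{-\lambda}=x$. Thus $x\mapsto x_\lambda$ is injective on $Y^\circ$, and its image contains $Y\setminus Z_{3r_1}$. By (5.5), every finitely supported function $p=O(1)$ satisfies
$$\sum_{x\in Y^\circ}p(x_\lambda)=\sum_{x\in Y^\circ}p(x)+O(H). \tag{6.3}$$

*Step 2: Taylor expansion.* Outside $Z$ we have $|\nabla\beta|\lesssim\mu_0$. Therefore, for $\rho\in\mathcal R$,
$$|v_x(\rho)|\lesssim\|\beta\|_{L^\infty(B_{r_1}(x))}\lesssim\|\beta\|_{L^2(B_{r_1}(x))}+\|\mu_0\|_{L^\infty(B_{r_1}(x))}.$$
By (5.4), this gives $\sum_{x\in Y^\circ}|v_x(\rho)|^2\lesssim H$. The stencils $(\rho+tv_x(\rho))_{\rho\in\mathcal R}$, $0\le t\le1$, are uniformly separated. Atoms outside $Y^\circ$ contribute $O(\varepsilon H)$ in total. Hence (6.1) equals
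$$\sum_{\rho\in\mathcal R}\mathcal V_{,\rho}(\mathcal R)\cdot\sum_{x\in Y^\circ}v_x(\rho)+O(\varepsilon H), \tag{6.4}$$
where $\mathcal V_{,\rho}$ is the derivative with respect to the point labelled $\rho$.

*Step 3: from bonds to gradients.* We average over a cell, as in the construction of the atomistic stress in [23, 28]. With $p(x)=\int_{\mathcal C}v_x$, identity (6.2) gives
$$v_x(\rho)=\int_0^1\!\!\int_{\mathcal C+t\rho}\nabla v_x\,\rho\;d\zeta\,dt+p(x)-p(x_\rho).$$
The sets $\mathcal C_{\lambda,t}=\mathcal C\cap(\mathcal C+t\rho-\lambda)$, $\lambda\in\Lambda$, partition $\mathcal C$. Again by (6.2),
$$\int_{\mathcal C+t\rho}\nabla v_x=\sum_\lambda\int_{\mathcal C_{\lambda,t}}\nabla v_{x_\lambda}.$$
Summing over $x$ and using (6.3), we obtain
$$\sum_{x\in Y^\circ}v_x(\rho)=\mathsf G\rho+O(H),\qquad\mathsf G:=\sum_{x\in Y^\circ}\int_{\mathcal C}\nabla v_x.$$
By (A1),
$$\sum_\rho\mathcal V_{,\rho}(\mathcal R)\cdot\mathsf G\rho=\partial W(\mathsf F):\mathsf F\mathsf G-\partial W(\mathsf I):\mathsf G=\mathsf S:\mathsf G.$$
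Thus (6.4) equals $\mathsf S:\mathsf G+O(\varepsilon H)$.

*Step 4: change of variables.* By (6.2) and Lemma 5.1, the cells $y_x(\mathcal C)$, $x\in Y^\circ$, are disjoint and cover $\mathbb R^d\setminus Z_{3r_1}$. On each of them,
$$\int_{\mathcal C}\nabla v_x=\int_{y_x(\mathcal C)}\big((\mathsf I+\beta)^{-1}-\mathsf I\big)\det(\mathsf I+\beta)=-\int_{y_x(\mathcal C)}\big(\beta+O(|\beta|^2)\big).$$
Hence $\mathsf G=-\int\beta+O(H)$. Similarly,
$$1-|y_x(\mathcal C)|=\int_{y_x(\mathcal C)}\big(\det(\mathsf I+\beta)-1\big)=\int_{y_x(\mathcal C)}\big(\operatorname{tr}\beta+O(|\beta|^2)\big).$$

A sufficiently large box $\Omega=\mathsf A[-k,k)^d$, $k\in\mathbb N$, contains exactly $|\Omega|$ atoms. All but $O(H)$ of them belong to $Y^\circ$. Their cells lie in $\Omega$ and fill it up to a volume $O(H)$. Summing the last identity gives $\int\operatorname{tr}\beta=O(H)$. Since $|\mathsf S|\lesssim\varepsilon$, we obtain (4.1). ∎

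### 6.2. Proof of Lemma 4.3

Let $\hat\delta(x)$ be the maximum of $\delta$ over $Y\cap B_{r_1+2a}(x)$. We claim that
$$|\mathcal V(Y_x)|\lesssim\varepsilon^2+\varepsilon\hat\delta(x).$$
This is clear if $\hat\delta(x)$ exceeds a small constant.

Otherwise $B_{r_1}(x)$ does not meet $\partial U$, so it lies in $U$ and carries a chart with $\xi(x)=0$. By Lemma 5.1, $|\nabla\xi-\mathsf Q^{\mathsf T}|\lesssim\hat\delta(x)$ on this ball, for some $\mathsf Q\in O(d)$. The relevant neighbours of $x$ are therefore at $x+\mathsf Q\rho+O(\hat\delta(x))$, $\rho\in\mathcal R$. Hence
$$\mathcal V(Y_x)=W(\mathsf F\mathsf Q)-W(\mathsf Q)+O(\varepsilon\hat\delta(x)).$$
By (V3) and (A1), $\partial W(\mathsf Q)=0$, and the claim follows. For the same reason, $\mathcal V(\mathcal R)=O(\varepsilon^2)$.

Only $O(N^d)$ terms in (6.1) are non-zero, and $\sum_x\hat\delta(x)^2\lesssim M$. The Cauchy–Schwarz inequality completes the proof. ∎

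### 6.3. Proof of Lemma 4.5

*Step 1: the path.* For $i\ne j$, consider the pairs
$$(b,n)=(\pm\mathsf Ae_i,\ \mathsf A^{-\mathsf T}e_j)\quad\text{and}\quad(b,n)=\big(\pm\mathsf A(e_i+e_j),\ \mathsf A^{-\mathsf T}(e_i-e_j)\big).$$
They satisfy $b\in\Lambda$, $n\cdot\Lambda=\mathbb Z$ and $b\cdot n=0$. The matrices $b\otimes n$ span the trace-free matrices. We may therefore choose a pair with $\mathsf S:(b\otimes n)\ge c\tau$.

Let $s=n\cdot z-\frac12$, and let $z'$ be the projection of $z$ onto $n^\perp$. Define
$$\phi(z)=\tfrac12\operatorname{sgn}(s)\min\Big\{1,\frac{(R-|z'|-|s|)_+}{|s|+|b|}\Big\},\qquad y_R(\lambda)=\mathsf F\big(\lambda+\phi(\lambda)b\big).$$
Every atom stays in its lattice plane $\{s=\text{const}\}$. Within such a plane, $\phi b$ has Lipschitz constant at most $1/2$. Interatomic distances are thus at least $\frac9{10}\min\{\ell/2,1/|n|\}\ge r_0$. The same holds with $t\phi$ in place of $\phi$, for $0\le t\le1$.

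Hence $X_R=y_R(\Lambda)$ is a continuous family with $X_R\in\mathscr X_{C_1(1+R)}(\mathsf F)$ and $X_0=\mathsf F\Lambda$.

*Step 2: the energy.* Let $\mathcal R'=\Lambda_*\cap B_{2r_{\rm cut}+|b|}$ and $D_\rho\phi(\lambda)=\phi(\lambda+\rho)-\phi(\lambda)$. Put $\alpha_\rho=V_{,\rho}(\mathsf F\mathcal R')\cdot\mathsf Fb$, so that $\sum_\rho\alpha_\rho\,n\cdot\rho=\mathsf S:(b\otimes n)$. Since $\sum_\lambda D_\rho\phi(\lambda)=0$, we have $\mathscr E_{\mathsf F}(X_R)=\sum_\lambda E_\lambda$, where
$$E_\lambda=V\big(\{\mathsf F(\rho+D_\rho\phi(\lambda)b)\}_{\rho\in\mathcal R'}\big)-W(\mathsf F)-\sum_\rho\alpha_\rho D_\rho\phi(\lambda)=O\big(\max_\rho|D_\rho\phi(\lambda)|^2\big).$$
Let $s_0=\max_{\rho\in\mathcal R'}|n\cdot\rho|$.

In a plane with $|s|>s_0$, we have $|D_\rho\phi|\lesssim1/|s|$. These differences vanish unless $R-2|s|-C\le|\lambda'|\le R-|s|+C$. The plane therefore contributes $O((2+R)^{d-2}/|s|)$, and it contributes nothing if $|s|>R+C$. The sum over all such planes is $O((2+R)^{d-2}\log(2+R))$.

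In a plane with $|s|\le s_0$, we have $E_\lambda=0$ for $|\lambda'|\ge R+C$. The atoms with $||\lambda'|-R|<C$ contribute $O((2+R)^{d-2})$.

Near each remaining atom, $\phi=\frac12\operatorname{sgn}s$. The map $\lambda\mapsto\lambda+\frac12\operatorname{sgn}(s)b$ takes $\Lambda$ onto $\Lambda+b/2$. Such an atom thus has site energy $W(\mathsf F)$, and $E_\lambda=-\sum_\rho\alpha_\rho D_\rho\phi(\lambda)$.

Each plane contains $c_nR^{d-1}+O((2+R)^{d-2})$ of these atoms, with $c_n>0$. Summing $\frac12D_\rho\operatorname{sgn}s$ over the planes gives $n\cdot\rho$. Their total contribution is therefore
$$-c_nR^{d-1}\,\mathsf S:(b\otimes n)+O((2+R)^{d-2}).\qquad∎$$

## 7. Proof of the Slip Inequality

### 7.1. Burgers vectors

Fix a Borel map that assigns to each point of $\mathbb R^d$ a nearest point of $\Lambda$. Let $\bar b(\Gamma)$ be the image of $b(\Gamma)$ under this map. By (B2),
$$|\bar b(\Gamma)-b(\Gamma)|\le\int_\Gamma h.$$
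We identify an oriented triangle or rectangle with its boundary. For $q\in[\frac12,1]$ we use that $|\cdot|^q$ is subadditive, and that $|\lambda|^q\lesssim|\lambda|$ for $\lambda\in\Lambda$. All constants below are independent of $q$.

**Lemma 7.1.** *If $\Gamma$ is a triangle or rectangle of diameter at most $2L$, then $\int_{\mathbb R^d}|\bar b(z+\Gamma)|\,dz\lesssim L^2M$.*

*Proof.* Let $\beta_L=e^{L^2\Delta}\beta$. By (B3),
$$\beta-\beta_L=-\int_0^{L^2}\operatorname{div}e^{t\Delta}(f+\operatorname{div}g)\,dt,\qquad L\nabla\beta_L=Le^{L^2\Delta}(f+\operatorname{div}g).$$
The operators acting on $f$ have norm $O(L)$ on $L^1$. Those acting on $g$ are uniformly bounded Fourier multipliers. Hence $|\beta-\beta_L|+L|\nabla\beta_L|\le p_1+p_2$, where $p_1,p_2\ge0$, $\|p_1\|_{L^1}\lesssim LM$ and $\|p_2\|_{L^2}^2\lesssim M$.

Integrate $\beta-\beta_L$ along $z+\Gamma$, and apply Stokes' theorem to $\beta_L$. This gives $|b(z+\Gamma)|\le P_1(z)+P_2(z)$, where $P_i$ is the convolution of $p_i$ with a positive measure of mass $O(L)$.

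Now $|\bar b|\le2|b|$, and $\bar b=0$ unless $|b|\ge\ell/2$. Therefore $|\bar b(z+\Gamma)|\lesssim P_1(z)+P_2(z)^2$. Integration in $z$ gives the claim. ∎

### 7.2. An isolated dislocation produces strain

For $i\ne j$, let $T_{ij}=\operatorname{conv}\{0,e_i,e_i+e_j\}$. The integer translates of these triangles triangulate the coordinate planes of $\mathbb Z^d$, that is, the integer translates of $\operatorname{span}(e_i,e_j)$. For $d=2$ there is only one such plane. We orient parallel triangles alike. Let $\mathcal K$ be the complex formed by the triangles contained in $[-3,3]^d$.

An *edge field* assigns a vector $t(k,k')=-t(k',k)\in\mathbb R^d$ to each oriented edge. The *stretch* of the edge is $t(k,k')\cdot(k'-k)$. We write $dt(T)$ for the sum of $t$ around a triangle $T$.

**Lemma 7.2.** *Let $t$ be an edge field on $\mathcal K$ all of whose stretches vanish. Suppose that each coordinate plane contains at most one triangle with $dt\ne0$. Then $dt(T_{ij})=0$ for all $i\ne j$.*

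*Proof.* Call a triangle *exceptional* if $dt\ne0$ on it.

*Step 1: tangential components.* Fix a plane, and let $t'$ be the projection of $t$ onto it. On a non-exceptional triangle, $t'$ is given by a linear map of the edge vector. This map is skew, because three directions have zero stretch. Two non-exceptional triangles with a common edge have the same skew map.

Let $T\subset[-2,2]^d$ be exceptional. The other triangles of its plane that share a vertex with $T$ are connected through edges, and they contain all three edges of $T$. Hence $dt'(T)=0$. This proves the lemma for $d=2$. For $d=3$, it shows that $dt(T)$ is normal to $T$ for every $T\subset[-2,2]^3$.

*Step 2: exceptional triangles form columns.* The circulations around the six outward-oriented faces of a unit cube sum to zero. By Step 1, parallel faces of any unit cube in $[-2,2]^3$ therefore have equal circulation.

An exceptional triangle in this box thus produces one in every cross-section of the column of cubes normal to it. Since a plane contains at most one exceptional triangle, there is at most one such column in each coordinate direction.

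*Step 3: rigidity around a column.* Suppose, without loss of generality, that $T_{12}$ or $T_{21}$ is exceptional. Then the squares $[0,1]^2\times\{k\}$, $|k|\le2$, have non-zero circulation. Choose $k\in\{-1,0,1\}$ such that the layer $\mathbb R^2\times[k,k+1]$ contains neither of the two possible horizontal columns. The eight cubes of this layer that surround $[0,1]^2\times[k,k+1]$ then have no exceptional triangle in their faces.

On each of these cubes, $t$ is the difference of a displacement of the vertices. As in Step 1, each face moves rigidly within its own plane, so both of its diagonals have zero stretch.

The four even vertices form a tetrahedron with six unstretched edges, so they undergo an infinitesimal rigid motion. Each odd vertex is joined to three even vertices by orthogonal unstretched edges, so it follows the same motion. Hence $t$ is given on the cube by a skew matrix.

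Cubes with a common face have the same skew matrix. The four edges of $[0,1]^2\times\{k\}$ belong to the eight cubes, so the circulation around this square vanishes. This is a contradiction. ∎

Now select any one triangle in each coordinate plane of $\mathcal K$. By Lemma 7.2 and finite-dimensional linear algebra, every edge field satisfies
$$|dt(T_{ij})|\lesssim\sum_{\text{edges}}|\text{stretch}|+\max_{T\text{ not selected}}|dt(T)|. \tag{7.1}$$
The constant is uniform, since there are only finitely many selections.

### 7.3. Decay across scales

For $\vartheta\in(0,\frac12]$ and $q=1-\vartheta$, define
$$G(L)=L^{-2}\sum_{i\ne j}\int_{\mathbb R^d}|\bar b(z+LT_{ij})|^q\,dz.$$
For $d=3$, this measures the dislocation length visible at scale $L$, with a concave weight on multiplicities. Lemma 7.1 gives $G(L)\lesssim M$.

**Lemma 7.3.** *There are constants $c\in(0,1)$ and $c_1,C>0$ such that, with $\mu_L=\mu\,\mathbb 1_{\{\mu>c_1/L\}}$,*
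$$G(12L)\le(1-c\vartheta)\,G(L)+\frac CL\big(\vartheta\|\mu_L\|_{L^1}+H\big)\qquad\text{for all }L>0.$$

*Proof.* In each coordinate plane of $\mathcal K$, take the second largest of the numbers $|\bar b(z+LT)|$, counted with multiplicity. Let $s(z)$ be the maximum of these values over the planes.

*Step 1: a dislocation is strained or has a neighbour.* Apply (7.1) to
$$t(k,k')=\int_{z+L[k,k']}\beta\,dz,$$
selecting in each plane a triangle with the largest $|\bar b|$. Let $\Sigma$ be the union of the edges of $\mathcal K$. By (B1) and (B2),
$$|\bar b(z+LT_{ij})|\le C\Big(s(z)+\int_{z+L\Sigma}(\mu+h)\Big).$$

We have $\mu\le c_1/L+\mu_L$. For small $c_1$, the term $c_1/L$ contributes at most $\ell/2$ to the right-hand side. The left-hand side is either zero or at least $\ell$, so this contribution can be absorbed. Considering which of the two remaining terms is larger, we obtain
$$|\bar b(z+LT_{ij})|^q\lesssim s(z)^q+\int_{z+L\Sigma}(\mu_L+h).$$
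Integration in $z$ gives
$$G(L)\lesssim L^{-2}\int s^q+L^{-1}\big(\|\mu_L\|_{L^1}+H\big). \tag{7.2}$$

*Step 2: merging neighbours decreases $G$.* The triangle $12T_{ij}$ consists of $78$ translates of $T_{ij}$ and $66$ translates of $T_{ji}$. Put
$$\Xi_{ij}(z)=\sum_{T\subset12T_{ij}}|\bar b(z+LT)|^q-\Big|\sum_{T\subset12T_{ij}}\bar b(z+LT)\Big|^q.$$

The circulation $b$ is additive. Hence $\bar b(z+12LT_{ij})-\sum_T\bar b(z+LT)$ is a lattice vector, bounded by a multiple of the integral of $h$ over the edges involved. Taking $q$-th powers, integrating and summing over $i\ne j$ gives
$$144L^2G(12L)\le144L^2G(L)-\sum_{i\ne j}\int\Xi_{ij}+CLH. \tag{7.3}$$

For $u\ge v\ge0$, concavity gives
$$u^q+v^q-(u+v)^q\ge(2-2^q)v^q\ge\vartheta v^q.$$
Thus $\Xi_{ij}(z)$ is at least $\vartheta$ times the $q$-th power of the second largest $|\bar b(z+LT)|$ with $T\subset12T_{ij}$.

Each planar section of $\mathcal K$ is a square of side $6$, and so lies in an integer translate of some $12T_{ij}$. Therefore
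$$\vartheta\int s^q\lesssim\sum_{i\ne j}\int\Xi_{ij}.$$
Combining this with (7.2) and (7.3) proves the lemma. ∎

### 7.4. Proof of Proposition 4.4

*Step 1: choice of the scale.* Let $\vartheta=1/\log J$ and $L_j=12^jJH/M$, and put
$$a_j=L_j^{-1}\big(\|\mu_{L_j}\|_{L^1}+H/\vartheta\big).$$
Summing a geometric series gives the pointwise bound $\sum_jL_j^{-1}\mu_{L_j}\lesssim\mu^2$. Hence $\sum_{j\ge0}a_j\lesssim M$. By Lemma 7.3,
$$G(L_j)\lesssim(1-c\vartheta)^jM+\sum_{i<j}\vartheta(1-c\vartheta)^{j-1-i}a_i.$$

The last term, summed over all $j$, is $O(M)$. For $j>J$, the first term is at most $e^{-cJ/\log J}M\lesssim M/J$. There is therefore some $j\in(J,2J]$ such that $L=L_j$ satisfies
$$G(L)\lesssim M/J,\qquad H\le LM/J,\qquad LM\lesssim200^JH. \tag{7.4}$$

*Step 2: slip along lines.* It suffices to estimate $\int\beta e_1$, since the other columns are treated in the same way. Write $z=(z_1,z')$, and let $m(z')$ be the lattice point assigned to $\int_{\mathbb R}\beta(z_1,z')e_1\,dz_1$. Then $m=0$ for $|z'|>N$. A line can be closed up outside the supports of $\beta$ and $h$, so (B2) gives
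$$\Big|\int\beta e_1\Big|\le\int|m|\,dz'+CH. \tag{7.5}$$

Let $i\ge2$ and $0<t\le L$. Tile the strip between the lines through $z'$ and $z'+te_i$ by rectangles of size $L\times t$. Up to a sign, $m(z'+te_i)-m(z')$ equals the sum of $\bar b$ over the rectangles plus a lattice vector. That vector is bounded by a multiple of the integral of $h$ over the edges.

Integrate in $z'$, and average over the position of the tiling along $e_1$. Lemma 7.1 gives
$$\int|m(\cdot+te_i)-m|\lesssim LM+H\lesssim LM. \tag{7.6}$$
For $t=L$, split each square into two triangles and take $q$-th powers. This gives
$$\int|m(\cdot+Le_i)-m|^q\lesssim LG(L)+H\lesssim LM/J. \tag{7.7}$$

*Step 3: choice of a grid.* Put $m_k=m(w+Lk)$ for $k\in\mathbb Z^{d-1}$, and write $k\sim k'$ for nearest neighbours. By (7.6), (7.7) and Markov's inequality, there is an offset $w\in[0,L)^{d-1}$ for which
$$\sum_{k\sim k'}|m_k-m_{k'}|\lesssim L^{2-d}M,\qquad\sum_{k\sim k'}|m_k-m_{k'}|^q\lesssim L^{2-d}M/J, \tag{7.8}$$
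and also
$$\sum_k\int_{[0,L)^{d-1}}|m(w+Lk+\zeta)-m_k|\,d\zeta\lesssim LM.$$
The last bound, together with (7.4) and (7.5), yields
$$\Big|\int\beta e_1\Big|\le L^{d-1}\sum_k|m_k|+C\,200^JH. \tag{7.9}$$

Let $u_k=\min\{|m_k|,J^4\}$. Since $(J^4)^{\vartheta}=e^4$, we have $|u_k-u_{k'}|\le e^4|m_k-m_{k'}|^q$. Hence
$$\sum_{k\sim k'}|u_k-u_{k'}|\lesssim L^{2-d}M/J. \tag{7.10}$$
The non-zero values of $u$ are at least $\min\{\ell,1\}$, and there are $O((1+N/L)^{d-1})$ of them.

*Step 4: the case $d=2$.* By (7.10), $\max_ku_k\lesssim M/J$. Take $c_0$ small. If $M\le c_0J$, then $u=0$, so all $m_k$ vanish. If $M\le c_0J^5$, then $u_k<J^4$, so $u_k=|m_k|$ and
$$L\sum_k|m_k|\lesssim(N+L)M/J.$$
In both cases, (7.9) and (7.4) give the claim.

*Step 5: the case $d=3$.* Finitely supported functions on $\mathbb Z^2$ satisfy the Sobolev inequality $\|v\|_{\ell^2}\le\sum_{k\sim k'}|v_k-v_{k'}|$. By (7.8) and (7.10),
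$$L\|m\|_{\ell^2}\lesssim M,\qquad L\|u\|_{\ell^2}\lesssim M/J.$$
Since the non-zero values of $u$ are bounded below, $\sum_ku_k\lesssim\|u\|_{\ell^2}^2$. By the Cauchy–Schwarz inequality, also $\sum_ku_k\lesssim(1+N/L)\|u\|_{\ell^2}$. Finally, $|m_k|\le u_k+J^{-4}|m_k|^2$. Altogether,
$$L^2\sum_k|m_k|\lesssim\frac MJ\min\Big\{\frac MJ,N+L\Big\}+\frac{M^2}{J^4}.$$
Together with (7.9) and (7.4), this completes the proof. ∎
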